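\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\tu}{\tilde u}

\begin{document}
\title{Odd Hasse numbers of formally real fields and algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every odd integer $n\geq 9$ is the Hasse number of a formally real field. This completes the list of Hasse numbers of such fields. We also determine which Pythagoras numbers can accompany an odd Hasse number, and we construct examples of the least possible virtual cohomological dimension. The proof uses correspondences between quadrics in algebraic cobordism and a formal group law of height two.
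\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a formally real field. A quadratic form over $F$ is called \emph{totally indefinite} if it is indefinite at every ordering of $F$. The \emph{Hasse number} of $F$ is
\[
\tu(F):=\sup\{\dim\varphi \ |\ \varphi \text{ is anisotropic and totally indefinite over } F\},
\]
with $\sup\emptyset=0$. Thus $\tu(F)$ is the dimension above which isotropy over $F$ can be tested over the real closures of $F$. Which integers occur as Hasse numbers is a question going back to the work of Elman, Lam and Prestel (\cite{ELP}, \cite{EP}; see also the survey \cite{HoffmannSurvey}). All even numbers occur, and $1,3,5,7$ do not. The aim of this paper is to show that all remaining odd numbers occur (Theorem \ref{thmHasse}). Hence the finite Hasse numbers of formally real fields are exactly
\[
0,\ 2,\ 4,\ 6,\ 8,\ 9,\ 10,\ 11,\ 12,\ 13,\ \dots
\]

Two other invariants are usually studied together with $\tu(F)$. The \emph{Pythagoras number} $p(F)$ is the least $p$ such that every sum of squares in $F$ is a sum of $p$ squares. The \emph{$u$-invariant} $u(F)$ of Elman--Lam \cite{EL} is the supremum of the dimensions of anisotropic forms that are torsion in the Witt ring. One has $u(F)\leq\tu(F)$, and $u(F)$ is even or infinite. We prove that, for odd $n$, a formally real field with $\tu(F)=n$ and $p(F)=p$ exists if and only if $n\geq 9$ and $2\leq p\leq 2^r<n$ for some $r$. Our fields satisfy $u(F)=n-1$. We do not address how large $\tu(F)-u(F)$ can be.

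The earlier constructions all descend from Merkurjev's fields of even $u$-invariant \cite{Merkurjev}. He passed repeatedly to function fields of quadrics of large dimension, while keeping the index of a division algebra fixed. This was adapted to formally real fields by Hornix \cite{Hornix} and by Hoffmann (\cite{HoffmannPyth}, \cite{HoffmannSurvey}), who also prescribed the Pythagoras number. Their fields have $\tu=u$ or $\tu=u+2$, so their Hasse numbers are even. In odd dimension one needs an invariant finer than the index. For nonreal fields, Izhboldin \cite{Izhboldin} found one in dimension $9$ and Vishik \cite{VishikU} in dimensions $2^r+1\geq 9$, and Karpenko \cite{Karpenko} has recently treated further odd dimensions, starting with $11$. We also use Merkurjev's tower. The ingredient that we add is an invariant which works in all odd dimensions $n\geq 9$ at once (Theorem \ref{thmMain}). Studying rationality over function fields of quadrics through algebraic cobordism is an idea of Vishik \cite{VishikGeneric}, and formal group laws of finite height were applied to quadratic forms by Sechin--Semenov \cite{SechinSemenov}. Our argument needs no cohomological operations.

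Section \ref{SecCob} collects the facts on the algebraic cobordism of quadrics that we use. In Section \ref{SecMod}, we introduce a quotient of the cobordism of a split quadric and prove a rigidity lemma for it. In Section \ref{SecMain}, we define the invariant and show that it is preserved by function fields of larger quadrics. The fields are constructed in Section \ref{SecHasse}. In Section \ref{SecCd}, we refine the construction so as to control the cohomological dimension.

All fields have characteristic zero and all quadratic forms are nondegenerate. For standard facts on quadratic forms we refer to \cite{Lam} and \cite{EKM}.

\section{Algebraic cobordism and quadrics}\label{SecCob}
Let $\Omega^*$ be the algebraic cobordism of Levine--Morel \cite{LevineMorel}. For a smooth variety $Y$, the ring $\Omega^*(Y)$ is additively generated by the classes of projective morphisms from smooth varieties to $Y$. It is an algebra over the Lazard ring $\LL$, which is a polynomial ring over $\ZZ$ on generators of negative degree, and $\Omega^*(Y)\otimes_{\LL}\ZZ=\CH^*(Y)$. We write the $2$-series of the universal formal group law as
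\[
[2](t)=t\,a(t),\qquad a(t)=\sum_{j\geq 0}a_jt^j,\qquad a_0=2.
\]
Specializing to the multiplicative law shows that $a_1\notin 2\LL$.

We fix the ring homomorphism $\varepsilon:\LL\to\FF_2$ classifying the Honda law of height two, whose $2$-series is $t^4$. Thus
\begin{equation}\label{eqHonda}
\varepsilon(a_3)=1,\qquad \varepsilon(a_j)=0\quad (j\neq 3).
\end{equation}
Set $\frp:=\ker\varepsilon$ and $K(Y):=\Omega^*(Y)/\frp\,\Omega^*(Y)$. We regard $K(Y)$ as an ungraded $\FF_2$-algebra.

For a variety $Y$ over $F$, let $\bar Y$ be its base change to an algebraic closure of $F$. A class in $\Omega^*(\bar Y)$ is \emph{$F$-rational} if it comes from $\Omega^*(Y)$. If $Q$ and $Y$ are smooth and projective, each $\alpha\in\Omega^*(Q\times Y)$ defines an $\LL$-linear map
\[
\alpha_*:\Omega^*(\bar Q)\to\Omega^*(\bar Y),\qquad x\mapsto \pr_{2*}(\bar\alpha\cdot\pr_1^*x),
\]
which takes $F$-rational classes to $F$-rational classes.

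Let $Q\subset\PP^{D+1}$ be a smooth quadric of dimension $D\geq 1$, and put $m=\lfloor D/2\rfloor$. Let $h$ be the first Chern class of $\mathcal O(1)$, and let $l_0,\dots,l_m$ be the classes of a flag of linear subspaces $\PP^0\subset\dots\subset\PP^m\subset\bar Q$. With $l_i:=0$ for $i<0$, we have $hl_i=l_{i-1}$. Since $\bar Q$ is cellular, $\Omega^*(\bar Q)$ is a free $\LL$-module, and the K\"unneth formula holds for products of such quadrics (\cite{NZ}, \cite{VishikYagita}). The elements
\[
h^0,\dots,h^m,\ l_m,\dots,l_0
\]
lift a basis of $\CH^*(\bar Q)$, so they form a basis of $\Omega^*(\bar Q)$. In particular, $\Omega^*(\bar Q)$ does not change under extensions of algebraically closed fields. Let $(x,y)\in\LL$ be the pushforward of $xy$ to the point. This pairing is perfect: its Gram determinant has degree zero, so it equals that of the intersection pairing on $\CH^*(\bar Q)$, which is $\pm1$.

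\begin{lem}\label{lemRelation}
For $0\leq i<D/2$, the class $l_i$ is independent of the flag, and
\begin{equation}\label{eqRelation}
h^{D-i}=\sum_{j=0}^i a_jl_{i-j}.
\end{equation}
\end{lem}
\begin{proof}
Since $\LL$ vanishes in positive degrees, every element of $\Omega^{D-i}(\bar Q)$ is a linear combination of $l_0,\dots,l_i$. The pushforward of $l_j$ to $\PP^{D+1}$ is $\xi^{D+1-j}$, where $\xi$ is the hyperplane class. Hence the pushforward is injective on $\Omega^{D-i}(\bar Q)$. This gives the first claim. The second follows because $h^{D-i}$ pushes forward to $[2](\xi)\,\xi^{D-i}$.
\end{proof}

\begin{lem}\label{lemLift}
Let $Q$ and $Y$ be smooth quadrics of positive dimension over $F$. Every $F(Q)$-rational class in $\Omega^*(\bar Y)$ equals $\alpha_*(l_0)$ for some $\alpha\in\Omega^*(Q\times Y)$.
\end{lem}
\begin{proof}
It suffices to treat the class of a morphism $Z\to Y_{F(Q)}$ with $Z$ smooth and projective over $F(Q)$. By resolution of singularities, it is the generic fiber over $Q$ of a morphism $\mathcal Z\to Q\times Y$, with $\mathcal Z$ smooth and projective over $F$. Let $\alpha$ be the class of this morphism, and let $\eta$ be the tautological $F(Q)$-point of $Q$. Since $\mathcal Z\to Q$ is smooth over the generic point, $\mathcal Z_{F(Q)}$ is transverse to $\eta\times Y_{F(Q)}$. Therefore $\alpha_*[\eta]=[Z\to Y_{F(Q)}]$. Over an algebraic closure of $F(Q)$ we have $[\eta]=l_0$, by Lemma \ref{lemRelation}.
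\end{proof}

\section{The modules $B_m$}\label{SecMod}
For $m\geq 1$, we set
\[
B_m:=\LL[t]/(t^m,a(t)).
\]
These modules are familiar from the bordism of real projective spaces (\textit{cf.} \cite{ConnerFloyd}). For $0\leq i<m$ we have
\begin{equation}\label{eqGraded}
t^iB_m/t^{i+1}B_m\cong\LL/2\LL.
\end{equation}
Indeed, suppose that $\lambda t^i\equiv a(t)g(t)$ modulo $t^{i+1}$. Since $a_0=2$ is not a zero divisor in $\LL$, the series $g$ is divisible by $t^i$, and so $\lambda\in2\LL$. Conversely, $2t^i\equiv a(t)t^i$ modulo $t^{i+1}$.

From now on we fix $d\geq 4$. Consider the ideal
\[
J:=\frp\,t^{d-1}\subset B_d.
\]
By (\ref{eqGraded}), the kernel of $B_d/J\to B_{d-1}$ is a copy of $\LL/\frp=\FF_2$ generated by $t^{d-1}$. In particular $t^{d-1}\notin J$. By (\ref{eqHonda}), we have
\[
\bar B:=B_d/\frp B_d=\FF_2[t]/(t^3).
\]
Since $d-1\geq3$, the projection $B_d\to\bar B$ factors through $B_{d-1}$. For an element $\mu$ of $B_d/J$ or of $\bar B$, let $\mu(0)\in\FF_2$ denote the constant term of its image in $\bar B$.

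\begin{lem}\label{lemRigid}
Every $\LL$-linear map $f:B_d\to B_d/J$ has the following properties, where $\mu:=f(1)$.
\begin{enumerate}[(i)]
\item For each $i\geq0$, the elements $f(t^i)$ and $\mu t^i$ have the same image in $B_{d-1}$.
\item $f(t^{d-1})=\mu(0)\,t^{d-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
In the ring $B':=B_d[a_1^{-1}]$ we have $t(a_1+a_2t+\cdots)=-2$. The second factor is a unit because $t$ is nilpotent. Thus $tB'=2B'$, and $B'$ is the sum of $2B'$ and the image of $\LL[a_1^{-1}]$. As $2$ is nilpotent in $B'$, the map $\LL[a_1^{-1}]\to B'$ is surjective. Hence, for each $i$, there are $N\geq 0$ and $\lambda\in\LL$ such that $a_1^Nt^i=\lambda$ in $B_d$. It follows that
\[
a_1^Nf(t^i)=\lambda\mu=a_1^N\mu t^i.
\]
Now $\LL/2\LL$ is a domain in which $a_1\neq0$. By (\ref{eqGraded}), $a_1$ is therefore not a zero divisor on $B_{d-1}$. This proves (i).

By (i), the $\LL$-linear map $x\mapsto f(x)-\mu x$ takes values in the kernel of $B_d/J\to B_{d-1}$, which is annihilated by $\frp$. So this map factors through $\bar B$, where $t^{d-1}=0$. We conclude that $f(t^{d-1})=\mu t^{d-1}=\mu(0)\,t^{d-1}$.
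\end{proof}

\section{Anisotropy over function fields of quadrics}\label{SecMain}
Let $\varphi$ be a quadratic form over $F$ of dimension $n=2d+1$, with $d\geq4$, and let $X$ be its quadric. Thus $\dim X=2d-1$. Define an $\LL$-linear map $\pi:\Omega^*(\bar X)\to B_d$ by
\[
\pi(h^i)=0,\qquad \pi(l_{d-1-i})=t^i\qquad(0\leq i\leq d-1).
\]
By (\ref{eqRelation}) we have $\pi(h^{d+i})=t^ia(t)=0$. Hence $\pi$ vanishes on all powers of $h$, and $\pi(hx)=t\,\pi(x)$ for all $x$. Let $\bar\pi:K(\bar X)\to\bar B$ be the reduction of $\pi$ modulo $\frp$.

\begin{defn}
Let $F'$ be an extension of $F$. We say that $\varphi$ \emph{satisfies} (C) \emph{over} $F'$ if $\pi(x)\in J$ for every $F'$-rational class $x\in\Omega^*(\bar X)$.
\end{defn}

\begin{lem}\label{lemBasic}
Condition {\rm (C)} has the following properties.
\begin{enumerate}[(i)]
\item If $\varphi$ satisfies {\rm (C)} over $F$, then $\varphi$ is anisotropic.
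\item If {\rm (C)} holds over each field in a chain, then it holds over their union.
\item If {\rm (C)} holds over $F$ and $Q$ is a smooth isotropic quadric of positive dimension, then {\rm (C)} holds over $F(Q)$.
\item For any field $k$, the generic form $\sum_{i\leq j}z_{ij}v_iv_j$ in $v_1,\dots,v_n$ satisfies {\rm (C)} over the rational function field $k(z_{ij})$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\varphi$ is isotropic, then $l_0$ is $F$-rational, whereas $\pi(l_0)=t^{d-1}\notin J$. This proves (i). A class over the union of a chain is defined over one of its members, which gives (ii). In (iii), the class $l_0$ on $\bar Q$ is $F$-rational, so by Lemma \ref{lemLift} every $F(Q)$-rational class on $\bar X$ is $F$-rational.

For (iv), let $\mathcal X$ be the universal quadric over the affine space with coordinates $z_{ij}$. It is a vector bundle over $\PP^{n-1}_k$, so $\Omega^*(\mathcal X)$ is spanned over $\LL$ by the powers of $h$. The restriction from $\mathcal X$ to its generic fiber $X$ is surjective, by the localization sequence \cite{LevineMorel}. Hence $\pi$ vanishes on all rational classes.
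\end{proof}

The construction of our fields rests on the next theorem.

\begin{thm}\label{thmMain}
Suppose that $\varphi$ satisfies {\rm (C)} over $F$. Let $P$ be the quadric of any quadratic form of dimension $n+1$ over $F$. Then $\varphi$ satisfies {\rm (C)} over $F(P)$.
\end{thm}

For the rest of this section, we assume that $\varphi$ satisfies (C) over $F$.

\subsection{Action of correspondences}
We keep the notation $\alpha_*$ for the reduction of $\alpha_*$ modulo $\frp$.

\begin{prop}\label{propAction}
Let $Q$ be a smooth quadric over $F$ of dimension $D\geq 2d-1$, and let $\alpha\in\Omega^*(Q\times X)$. There is an element $\mu_\alpha\in\bar B$ such that
\begin{equation}\label{eqAction}
\bar\pi\alpha_*(h^j)=0\quad(j\geq0),\qquad
\bar\pi\alpha_*(l_{d-1-i})=\mu_\alpha t^i\quad(0\leq i\leq d-1),
\end{equation}
and
\begin{equation}\label{eqPoint}
\pi\alpha_*(l_0)\equiv\mu_\alpha(0)\,t^{d-1}\pmod J.
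\end{equation}
\end{prop}
\begin{proof}
The classes $\alpha_*(h^j)$ are $F$-rational, so $\pi\alpha_*(h^j)\in J$ by (C). This gives the first equality in (\ref{eqAction}). Consider the $\LL$-linear map
\[
\LL[t]/(t^d)\to B_d/J,\qquad t^i\mapsto\pi\alpha_*(l_{d-1-i}).
\]
Since $d-1<D/2$, formula (\ref{eqRelation}) shows that it sends $t^ia(t)$ to the class of $\pi\alpha_*(h^{D-d+1+i})$, which is zero. It therefore induces an $\LL$-linear map $f:B_d\to B_d/J$. The remaining claims follow from Lemma \ref{lemRigid}, with $\mu_\alpha$ the image of $f(1)$ in $\bar B$.
\end{proof}

We identify $\bar B\otimes\bar B$ with $\FF_2[t_1,t_2]/(t_1^3,t_2^3)$. For $\beta\in\Omega^*(X\times X)$, we regard $\bar\beta$ as an element of $K(\bar X)\otimes K(\bar X)$ and set
\[
b(\beta):=(\bar\pi\otimes\bar\pi)(\bar\beta)\in\bar B\otimes\bar B.
\]

\begin{lem}\label{lemSquare}
For every $\beta\in\Omega^*(X\times X)$, we have $(t_1+t_2)\,b(\beta)=0$.
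\end{lem}
\begin{proof}
Proposition \ref{propAction} for $Q=X$ gives $\bar\pi\beta_*=\mu_\beta\bar\pi$, since the two sides agree on a basis. Let $\{x_i\}$ and $\{x_i^\vee\}$ be dual bases of $K(\bar X)$. Then $\bar\beta=\sum_i x_i^\vee\otimes\beta_*(x_i)$, and so
\[
b(\beta)=(1\otimes\mu_\beta)\sum_i\bar\pi(x_i^\vee)\otimes\bar\pi(x_i).
\]
Multiplication by $h$ is self-adjoint, hence $\sum_i hx_i^\vee\otimes x_i=\sum_i x_i^\vee\otimes hx_i$. Applying $\bar\pi\otimes\bar\pi$, we get $t_1b(\beta)=t_2b(\beta)$.
\end{proof}

\subsection{The image of the diagonal}
Let $P$ be a smooth quadric of dimension $2d$ over $F$. To $\alpha\in\Omega^*(P\times X)$ we attach the class
\[
\beta_\alpha:=\pr_{23*}\big(\pr_{12}^*\alpha\cdot\pr_{13}^*\alpha\big)\in\Omega^*(X\times X),
\]
where the projections are those of $P\times X\times X$. If $\{y_i\}$ and $\{y_i^\vee\}$ are dual bases of $K(\bar P)$, then $\bar\alpha=\sum_iy_i^\vee\otimes\alpha_*(y_i)=\sum_iy_i\otimes\alpha_*(y_i^\vee)$. Hence
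\begin{equation}\label{eqBeta}
\bar\beta_\alpha=\sum_i\alpha_*(y_i)\otimes\alpha_*(y_i^\vee).
\end{equation}

\begin{lem}\label{lemDiagonal}
We have $b(\beta_\alpha)\equiv\mu_\alpha(0)\,(t_1+t_2)$ modulo $(t_1,t_2)^2$.
\end{lem}
\begin{proof}
Let $H\subset K(\bar P)$ be the span of the powers of $h$. By (\ref{eqHonda}) and (\ref{eqRelation}), we have $h^{2d-i}=l_{i-3}$ in $K(\bar P)$ for $0\leq i\leq d-1$. Thus $H$ has the basis
\[
h^0,\dots,h^d,\quad h^{d+1}=l_{d-4},\ \dots,\ h^{2d-3}=l_0,
\]
and $h^{2d-2}=0$. The pairing $(h^i,h^j)$ equals $1$ for $i+j=2d-3$ and vanishes for $i+j>2d-3$. So the pairing is nondegenerate on $H$, and $K(\bar P)=H\oplus H^\perp$. The subspace $H^\perp$ is stable under $h$. It maps isomorphically onto $K(\bar P)/H$, which has the basis $l_d,l_{d-1},l_{d-2},l_{d-3}$.

Let $e\in H^\perp$ be the element congruent to $l_d$ modulo $H$, and put $e_i:=h^ie$. Then $e_i\equiv l_{d-i}$ modulo $H$, the elements $e_0,\dots,e_3$ form a basis of $H^\perp$, and $h^4e=0$. The value $(e_i,e_j)$ depends only on $i+j$ and vanishes for $i+j>3$. Since the pairing is nondegenerate on $H^\perp$, it equals $1$ for $i+j=3$. Consequently the dual basis of $H^\perp$ has the form
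\[
e_i^\vee=e_{3-i}+\sum_{j>3-i}c_{ij}e_j,\qquad c_{ij}\in\FF_2.
\]

Put $\theta:=\bar\pi\alpha_*$ and $\mu:=\mu_\alpha$. By (\ref{eqAction}), $\theta$ vanishes on $H$, and
\[
\theta(e_1)=\mu,\qquad\theta(e_2)=\mu t,\qquad\theta(e_3)=\mu t^2.
\]
Applying (\ref{eqBeta}) to a basis adapted to $H\oplus H^\perp$, we obtain
\[
b(\beta_\alpha)=\sum_{i=0}^3\theta(e_i)\otimes\theta(e_i^\vee).
\]
The term $i=0$ is divisible by $t_2^2$, and the term $i=3$ is divisible by $t_1^2$. Modulo $(t_1,t_2)^2$, the terms $i=1$ and $i=2$ are $\mu(0)^2t_2$ and $\mu(0)^2t_1$. Since $\mu(0)\in\FF_2$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}
Let $y\in\Omega^*(\bar X)$ be $F(P)$-rational. By Lemma \ref{lemLift}, we can write $y=\alpha_*(l_0)$ with $\alpha\in\Omega^*(P\times X)$. Lemmas \ref{lemSquare} and \ref{lemDiagonal} give
\[
0=(t_1+t_2)\,b(\beta_\alpha)\equiv\mu_\alpha(0)\,(t_1^2+t_2^2)\pmod{(t_1,t_2)^3}.
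\]
In $\FF_2[t_1,t_2]/(t_1^3,t_2^3)$, the element $t_1^2+t_2^2$ does not lie in $(t_1,t_2)^3$. Hence $\mu_\alpha(0)=0$, and (\ref{eqPoint}) shows that $\pi(y)\in J$. \qed

\section{Hasse numbers and Pythagoras numbers}\label{SecHasse}
We write $IF$ for the fundamental ideal of the Witt ring of $F$, and $F(q)$ for the function field of the quadric of a form $q$. If $q$ is anisotropic, $i_1(q)$ denotes its Witt index over $F(q)$. We use the following three known results. In (a) and (b), $\tau$ and $q$ are anisotropic forms over $F$.
\begin{enumerate}[(a)]
\item If $\dim\tau\leq2^r<\dim q$, then $\tau$ is anisotropic over $F(q)$ (Hoffmann \cite{HoffmannSep}).
\item If $\tau$ is isotropic over $F(q)$, then $\dim q-i_1(q)\leq\dim\tau-i_1(\tau)$ (Karpenko--Merkurjev \cite{KM}).
\item If $F$ is formally real and $\tu(F)<\infty$, then every form over $F$ has a diagonalization $\qf{c_1,\dots,c_m}$ such that, at each ordering, $c_i>0$ implies $c_{i+1}>0$ (Elman--Prestel \cite{EP}). In particular, a form that is negative definite at no ordering represents a totally positive element.
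\end{enumerate}

\begin{thm}\label{thmHasse}
Let $n$ and $p$ be positive integers with $n$ odd. There is a formally real field $E$ with $\tu(E)=n$ and $p(E)=p$ if and only if
\begin{equation}\label{eqRange}
n\geq9\qquad\text{and}\qquad 2\leq p\leq2^r<n\ \text{ for some } r.
\end{equation}
In this case $E$ can be chosen to be a uniquely ordered extension of any given ordered field, with $u(E)=n-1$.
\end{thm}

The necessity of (\ref{eqRange}) is classical (\textit{cf.} \cite{EL}, \cite{ELP}). We include the argument, since it is used again in Section \ref{SecCd}.

\begin{lem}\label{lemNec}
Let $F$ be formally real with $\tu(F)=n$ odd. Then $I^3F$ has nonzero torsion, and {\rm (\ref{eqRange})} holds for $p=p(F)$.
\end{lem}
\begin{proof}
Let $\varphi$ be anisotropic and totally indefinite of dimension $n$, and let $c$ be its signed discriminant. The form $\varphi\perp\qf{-c}$ is totally indefinite of dimension $n+1$, hence isotropic. Thus $\varphi\cong\psi\perp\qf c$ with $\psi\in I^2F$. Since $\varphi$ is totally indefinite, $-c\psi$ is negative definite at no ordering. By (c), it represents a totally positive element $y$.

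The class of $\qf{1,-y}\otimes\psi$ is a torsion element of $I^3F$. If it were zero, then $y\psi\cong\psi$, so $\psi$ would represent $-c$ and $\varphi$ would be isotropic. Hence this class is nonzero. As $I^2F$ is additively generated by $2$-fold Pfister forms, there is such a form $\sigma$ for which $\qf{1,-y}\otimes\sigma$ is not hyperbolic. This is an anisotropic torsion form of dimension $8$, so $n\geq9$. Moreover $y$ is not a square, so $p(F)\geq2$.

Finally, suppose that a totally positive element $w$ is not a sum of $2^{r-1}$ squares. Then the torsion Pfister form $2^{r-1}\times\qf{1,-w}$ is anisotropic, and so $2^r<n$. This gives the remaining inequality.
\end{proof}

Now assume (\ref{eqRange}), write $n=2d+1$, and let $k$ be an ordered field. Let
\[
F_0:=k(x_1,\dots,x_p,\ z_{ij}\ (1\leq i\leq j\leq n))
\]
be a rational function field, and consider the forms
\[
\varphi:=\sum_{i\leq j}z_{ij}v_iv_j,\qquad \tau:=(p-1)\times\qf1\perp\qf{-w},\quad\text{where } w:=x_1^2+\dots+x_p^2.
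\]
The forms with $d+1$ positive and $d$ negative squares make up a nonempty open semialgebraic set. We can therefore extend the ordering of $k$ to $F_0$ so that $\varphi$ has signature $1$. By Cassels' theorem \cite[Chapter IX]{Lam}, $w$ is not a sum of $p-1$ squares in $F_0$, so $\tau$ is anisotropic.

\begin{defn}
An ordered extension $F$ of $F_0$ is \emph{admissible} if $\varphi$ satisfies (C) over $F(\sqrt{-1})$ and $\tau$ is anisotropic over $F$.
\end{defn}

By Lemma \ref{lemBasic}, the field $F_0$ is admissible, and so is the union of a chain of admissible ordered fields.

\begin{lem}\label{lemStep}
Let $F$ be admissible, and let $q$ be a form over $F$ of one of the following types:
\begin{enumerate}[(i)]
\item $\dim q=n+1$ and $q$ is indefinite at the given ordering;
\item $q=p\times\qf1\perp\qf{-c}$ with $c>0$.
\end{enumerate}
Then the ordering extends to $F(q)$, and $F(q)$ is admissible.
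\end{lem}
\begin{proof}
The quadric of $q$ has a smooth point over the real closure of $F$, so the ordering extends.

For type (i), condition (C) over $F(q)(\sqrt{-1})$ follows from Theorem \ref{thmMain}, applied over $F(\sqrt{-1})$. For type (ii), the form $q$ is isotropic over $F(\sqrt{-1})$ because $p\geq2$, and Lemma \ref{lemBasic}\,(iii) applies.

It remains to check that $\tau$ stays anisotropic (\textit{cf.} \cite{HoffmannPyth}). This is clear if $q$ is isotropic, since $F(q)/F$ is then purely transcendental. Suppose that $q$ is anisotropic. For type (i), we have $\dim\tau=p\leq2^r<\dim q$, and (a) applies. For type (ii), the form $q$ has exactly one negative square over the ordered field $F(q)$, so $i_1(q)=1$. Thus $\dim q-i_1(q)=p>\dim\tau-i_1(\tau)$, and (b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmHasse}]
By Lemma \ref{lemNec}, only the existence of $E$ remains to be shown. Given an admissible field $F_s$, well-order the forms of types (i) and (ii) over $F_s$. Adjoin their function fields one after another, extending the ordering at each step and taking unions at limit ordinals. Each form keeps its type under ordered extensions. By Lemma \ref{lemStep}, we obtain an admissible field $F_{s+1}$ over which all these forms are isotropic. The field $E:=\bigcup_{s\geq0}F_s$ is admissible, and every form of type (i) or (ii) over $E$ is isotropic.

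By type (ii), every positive element of $E$ is a sum of $p$ squares. Hence $E$ has only one ordering, and $p(E)\leq p$. Since $\tau$ is anisotropic over $E$, we have $p(E)=p$.

An indefinite form of dimension greater than $n$ contains a subform of type (i), so $\tu(E)\leq n$. The form $\varphi$ is indefinite, and it is anisotropic over $E(\sqrt{-1})$ by Lemma \ref{lemBasic}\,(i). Hence $\tu(E)=n$.

Finally, $\varphi$ contains a subform of dimension $n-1$ and signature $0$. This subform is torsion by Pfister's local--global principle. Since $u(E)$ is even and at most $n$, we get $u(E)=n-1$.
\end{proof}

\section{Fields of virtual cohomological dimension three}\label{SecCd}
If a formally real field $F$ satisfies $\cd_2F(\sqrt{-1})\leq2$, then $I^3F(\sqrt{-1})=0$, and hence $I^3F$ is torsion free \cite[\S35]{EKM}. By Lemma \ref{lemNec}, an odd Hasse number therefore forces $\cd_2F(\sqrt{-1})\geq3$. We show that this bound is attained for every odd $n\geq9$. For this we need two more kinds of extensions that preserve (C).

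\begin{lem}\label{lemMore}
Let $\varphi$ be a form of odd dimension $n\geq9$ that satisfies {\rm (C)} over $F$. Then it satisfies {\rm (C)} over every extension of $F$ of odd degree, and over the function field of every $4$-fold Pfister form.
\end{lem}
\begin{proof}
By (\ref{eqGraded}), the module $B_d/J$ has a filtration whose quotients are $\LL/2\LL$ or $\LL/\frp$. So every $\lambda\in\LL\setminus\frp$ acts injectively on $B_d/J$. Given a class $y\in\Omega^*(\bar X)$ that is rational over the extension, it thus suffices to find $\lambda\notin\frp$ such that $\lambda y$ is $F$-rational.

Let $F'/F$ have odd degree. The Galois group acts trivially on $\Omega^*(\bar X)$ by Lemma \ref{lemRelation}. Pushing forward along $X_{F'}\to X$ therefore shows that $[F':F]\,y$ is $F$-rational.

Let $Q$ be the quadric of a $4$-fold Pfister form, so that $\dim Q=14$. By Lemma \ref{lemLift}, it is enough to find $\lambda\notin\frp$ such that $\lambda l_0\in\Omega^*(\bar Q)$ is $F$-rational. This also follows from \cite{VishikYagita}; here is a direct proof. The Pfister form is hyperbolic over $F(Q)$, so we may take $l_7$ to be $F(Q)$-rational. By Lemma \ref{lemLift}, there is $\gamma\in\Omega^*(Q\times Q)$ with $\gamma_*(l_0)=l_7$. By (\ref{eqRelation}), we obtain the $F$-rational class
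\[
h^7\gamma_*(h^{11})=a_3l_0+\sum_{j=0}^2a_j\,h^7\gamma_*(l_{3-j}).
\]
Every multiple of $h^7$ is an $\LL$-linear combination of $l_0$ and powers of $h$, and the latter are $F$-rational. Hence $\lambda l_0$ is $F$-rational for some $\lambda\in a_3+(a_0,a_1,a_2)$. By (\ref{eqHonda}), we have $\varepsilon(\lambda)=1$.
\end{proof}

\begin{thm}\label{thmCd}
For every odd $n\geq9$, there is a uniquely ordered field $E$ with
\[
\tu(E)=n,\qquad u(E)=n-1,\qquad p(E)=2,\qquad \cd E(\sqrt{-1})=3.
\]
\end{thm}
\begin{proof}
We repeat the construction of Section \ref{SecHasse} with $p=2$, dropping the condition on $\tau$ from the definition of an admissible field. We allow two further steps over an admissible field $F$.

First, given a polynomial of odd degree, we adjoin a root of an irreducible factor of odd degree. The ordering extends, and the new field is admissible by Lemma \ref{lemMore}.

Second, let $Q$ be the quadric of a $4$-fold Pfister form over $F(\sqrt{-1})$, let $Q'$ be its conjugate, and let $W$ be its Weil restriction to $F$. The smooth variety $W$ has a point over the real closure of $F$, so the ordering extends to $F(W)$. The field $F(W)(\sqrt{-1})$ is the function field of $Q\times Q'$. Hence $Q$ is isotropic over it, and $F(W)$ is admissible by two applications of Lemma \ref{lemMore}.

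We perform all these steps, together with those of Lemma \ref{lemStep}, in passing from $F_s$ to $F_{s+1}$. As before, $E=\bigcup_sF_s$ is uniquely ordered, with $\tu(E)=n$, $u(E)=n-1$ and $p(E)\leq2$. Lemma \ref{lemNec} gives $p(E)=2$.

Every polynomial of odd degree over $E$ has a root, so the absolute Galois group of $E$ is a pro-$2$ group. All $4$-fold Pfister forms over $E(\sqrt{-1})$ are hyperbolic. Since Galois cohomology with coefficients in $\ZZ/2$ is generated by symbols \cite{Voevodsky}, we get $H^4(E(\sqrt{-1}),\ZZ/2)=0$. Therefore $\cd E(\sqrt{-1})\leq3$. The opposite inequality was shown at the beginning of this section.
\end{proof}

\end{document}
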